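\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[OT2,OT1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bt}{\mathbf t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
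\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[The $2$-converse over totally real fields]{On the $2$-converse to a theorem of Gross--Zagier and Kolyvagin over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the $2$-converse to the theorem of Gross--Zagier and Kolyvagin, in Selmer coranks zero and one, for modular elliptic curves with a rational point of order two over an arbitrary totally real field, whenever Heegner points exist. Nothing is assumed about the reduction of the curve at $2$, the splitting of $2$, or localization maps. Together with a theorem of Smith, this gives Goldfeld's conjecture, the rank part of the Birch and Swinnerton-Dyer conjecture for $100\%$ of quadratic twists, and finiteness of their Tate--Shafarevich groups, for most such curves.
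\end{abstract}
\maketitle

\section{Statement of the main result}
Let $F$ be a totally real field and $E$ a modular elliptic curve over $F$. Its $2^\infty$-Selmer group sits in the exact sequence
\[
0\to E(F)\otimes\Q_2/\Z_2\to \Sel(F,E[2^\infty])\to \sha(E/F)[2^\infty]\to 0 .
\]
Write $w(E/K)$ for the root number of $E$ over a field $K$. The purpose of this article is to recover the analytic rank from this Selmer group.

\begin{thm}\label{thm:main}
If
\begin{enumerate}
\item[(tors)] $E(F)[2]\neq0$,
\item[(sgn)] $w(E/K)=-1$ for some totally imaginary quadratic extension $K/F$, and
\item[(cork)] $r:=\cork_{\Z_2}\Sel(F,E[2^\infty])$ is $0$ or $1$,
\end{enumerate}
then $\ord_{s=1}L(E/F,s)=r$. In particular, $\rk_\Z E(F)=r$ and $\#\sha(E/F)<\infty$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item Assumption (sgn) is what makes Heegner points available. It holds if $[F:\Q]$ is odd or if $j(E)$ is not integral.
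\item The curve may have any reduction at the primes above $2$, and these primes may have any ramification and residue degree. The converse is strong: we assume neither that $\sha(E/F)[2^\infty]$ is finite nor the localization hypothesis (res) of \cite{Kim}.
\item Modularity is known when $[F:\Q]\le3$; see \cite{FLS,DNS} for degrees two and three.
\end{enumerate}
\end{rem}

Combining Theorem \ref{thm:main} with the forward direction (Theorems \ref{thm:FH}, \ref{thm:parity}, \ref{thm:GZ} and \ref{thm:Kol}) gives an equivalence.

\begin{cor}
Assume \textup{(tors)} and \textup{(sgn)}, and let $r\in\{0,1\}$. Then
\[
\rk_\Z E(F)=r,\ \#\sha(E/F)[2^\infty]<\infty\iff \ord_{s=1}L(E/F,s)=r .
\]
\end{cor}

The strong form of the converse is what is needed for statistical applications.

\begin{cor}\label{cor:goldfeld}
Let $E:y^2=x(x^2+ax+b)$ be modular over $F$, with $[F:\Q]$ odd or $j(E)$ not integral. Assume either that $E[2]\subset E(F)$ and $E$ has no cyclic $4$-isogeny over $F$, or that none of $b$, $a^2-4b$, $b(a^2-4b)$ is a square in $F$. Order the quadratic twists of $E$ as in \cite{Smith}. Then half of them have analytic rank $0$ and half have analytic rank $1$. For $100\%$ of them, the rank equals the analytic rank and $\sha$ is finite.
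\end{cor}
\begin{proof}
By \cite[Theorem 2.14 and \S3.1]{Smith}, applied in the second case to both $E$ and its $2$-isogenous curve, $100\%$ of the twists satisfy (cork). All of them satisfy (tors) and (sgn). The root number is equidistributed because $F$ has a real place.
\end{proof}

For example, Corollary \ref{cor:goldfeld} applies to the congruent number curve $y^2=x^3-x$ over every totally real field of odd degree.

Over $\Q$, the first general $p$-converse theorems are due to Skinner \cite{Ski} and W.~Zhang \cite{WZ}. Kim \cite{Kim} completed the converse under the assumption that all of $\sha$ is finite. The strong converse over $\Q$ has recently been announced by OpenAI, for $p=2$ in \cite{OA1,OA2} and for every $p$ in \cite{OA3}. Burungale and Tian \cite{BT} give another account of the rank zero $2$-converse when the $2$-division field is abelian. For $F=\Q$, Theorem \ref{thm:main} is the main result of \cite{OA1}. For $F\ne\Q$, earlier work that we know of concerns curves with complex multiplication (see \cite{BCST}), or real quadratic fields with $p>5$ a multiplicative prime and $\sha[p^\infty]$ finite \cite{BJPV}. We do not treat odd $p$, or curves with $E[2]$ irreducible.

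The strategy comes from \cite{OA1,OA2}. One places $E$ at a vertex of a large cube of quadratic twists, controls the other vertices through coefficients of weight $3/2$ and a contraction rule for graphs of residue symbols, and transfers non-vanishing to $E$ by congruences in a tame deformation. The use of $\theta\equiv1\pmod 2$ goes back to Ono and Skinner \cite{OS}. In \cite{OA1} and \cite{BT}, the basic lower bound rests on Kato's Euler system and the Ferrero--Washington theorem. Neither is available over $F$, so we use Heegner points alone, as \cite{OA2} does over $\Q$ for part of its argument. The main input is Theorem \ref{thm:bound}, a form of Kolyvagin's bound at a reducible prime $2$ with an error independent of the CM field. We then prove the transfer by the maximum principle, prove the contraction rule adelically, and give a short construction of the cubes.

\section{Preliminaries}
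We assume (tors) throughout. The valuation $\ord$ is normalized by $\ord(2)=1$. We write $A^m$ for the twist of $A$ by $F(\sqrt m)$, and $\chi_m$ for the corresponding character. A fixed complex conjugation is denoted by $c$.

\subsection{Quadratic twists}
The letter $S$ denotes a finite set of primes of $F$, containing those dividing $2$, the different and the conductor of $E$, such that $\cO_{F,S}$ has trivial narrow class group. Call $m\in\cO_{F,S}$ \emph{neutral} if it is squarefree, totally positive, and a square in $F_v$ for all $v\in S$. By class field theory, such an $m$ is determined up to squares by its ideal, and we identify the two. Let $\nu(m)$ be its number of prime factors. If $A$ is a twist of $E$ with good reduction outside $S$, then $w(A^m/F)=w(A/F)$ for neutral $m$.

\begin{thm}[Friedberg--Hoffstein {\cite[Theorem B]{FH}}]\label{thm:FH}
For such an $A$, there are infinitely many neutral $m$ with $\ord_{s=1}L(A^m,s)\le1$.
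\end{thm}

\begin{thm}[Dokchitser--Dokchitser \cite{DD11}]\label{thm:parity}
If $A/F$ has a $2$-isogeny, then $w(A/F)=(-1)^{\cork\Sel(F,A[2^\infty])}$.
\end{thm}

\subsection{Galois images}
Let $K/F$ be a totally imaginary quadratic extension, ramified at an odd prime where $E$ has good reduction. Then $K\cap F(E[2^\infty])=F$. So the image of $G_K$ in $\mathrm{GL}(T_2E)$ does not depend on $K$. It is a pro-$2$ group, acts absolutely irreducibly on $T_2E\otimes\Q_2$, and contains a homothety of infinite order. Let $K[\infty]$ be the union of the ring class fields of $K$.

\begin{lem}\label{lem:image}
\begin{enumerate}
\item The extension $K(E[2^\infty])\cap K[\infty]$ of $F$ is multiquadratic. Hence the $2$-power torsion of all twists of $E$ over $K[\infty]$ is bounded independently of $K$.
\item There is $g_0\in\mathrm{SL}(T_2E)$, independent of $K$, whose eigenvalues are not roots of unity and which has the following property. Some $\gamma_0\in G_K$ acts as $g_0$, and acts trivially on the maximal pro-$2$ subextension of $K[\infty]/K$ and on all $2$-power roots of elements of $K^\times$.
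\end{enumerate}
\end{lem}
\begin{proof}
On the Galois group of the intersection over $K$, the element $c$ acts both by inversion and trivially. This gives (1). By (1), some $x\in G_{K[\infty]}$ acts on $T_2E$ as a fixed element of determinant $1$ whose eigenvalues are not roots of unity. Let $\gamma\in G_K$ act as a fixed homothety $z$ of infinite order. In the maximal pro-$2$ quotient of $G_K$, take $\gamma_0=\gamma x\gamma^{-1}x^{-z^2}$.
\end{proof}

\subsection{Heegner points}
A \emph{Heegner datum} is a pair $(A,D)$, where $A$ is a twist of $E$ with good reduction outside $S$ and $D$ is a totally negative $S$-unit. We require that $w(A/F(\sqrt D))=-1$, and that $F(\sqrt D)$ be ramified at an odd prime where $E$ has good reduction. For neutral $m$ put $K_m=F(\sqrt{Dm})$, and let $\eta_m$ be its character.

The fields $K_m$ have the same completions at $S$. So the local root numbers attach to all of them the same quaternion algebra $B$, split at one real place and at all primes outside $S$. For $v\in S$ fix $x_v\in B_v$ with $x_v^2=D$. Fix a compact open subgroup $U=\prod U_v$ of $\widehat B^\times/\widehat F^\times$, maximal outside $S$, and a parametrization $f:X_U\to A$ by the Shimura curve. We normalize $f$ by the Hodge class and take it to be a test vector for the tori $F_v[x_v]^\times$, as in \cite{YZZ}. We shrink $U$ so that, for $v\in S$, the group $U_v$ is torsion-free, has square reduced norms, and does not conjugate $x_v$ to $-x_v$. Points are considered in $A(\cdot)\otimes\Z_2$. After multiplying $f$ by a fixed integer, Lemma \ref{lem:image} lets us ignore torsion.

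We use CM points whose embedding at each $v\in S$ sends $\sqrt{Dm}$ to a multiple of $x_v$. Let $y_m\in A(K_m)$ be the sum of $f$ over a Galois orbit of such points of conductor $1$ outside $S$. For neutral $d$, let $z(d)$ be the $\chi_d$-weighted sum over an orbit of such points for $K_1$ of conductor $d$. It is a point of $A^d(K_1)$, and $z(1)=y_1$.

\begin{thm}[{Yuan--Zhang--Zhang \cite[Theorem 1.2]{YZZ}, Cai--Shu--Tian \cite[Theorems 1.5, 1.6]{CST}}]\label{thm:GZ}
There are non-zero constants $C_1,C_2$, depending only on the choices above, such that
\[
\hat h(y_m)=C_1\,\mathrm N(m)^{1/2}L'(A/K_m,1),\qquad \hat h(z(d))=C_2\,\mathrm N(d)\,L'(A^d/K_1,1).
\]
\end{thm}

\begin{thm}[Kolyvagin--Logachev, Nekov\'a\v r {\cite[Theorem 3.2]{Nek07}}]\label{thm:Kol}
If $y_m\ne0$, then $A(K_m)$ has rank one and $\sha(A/K_m)$ is finite. The same holds for $z(d)$ and $A^d/K_1$.
\end{thm}

These theorems show that, up to sign, $y_m$ does not depend on the orbit. For a non-zero point $y$ in a group of rank one, let $\ind(y)$ be the valuation of its index modulo torsion. Put
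\[
\delta(A/K)=\ord\Bigl(\#\sha(A/K)[2^\infty]\cdot\prod_wc_w(A/K)\Bigr).
\]

\section{Kolyvagin's argument in a tame family}\label{sec:kol}
Fix a Heegner datum. The symbols $C$ and $O(1)$ denote constants that depend only on the datum and on $S$. In this section we prove two statements.

\begin{thm}\label{thm:bound}
If $m$ is neutral and $y_m\neq0$, then $2\ind(y_m)\ge\delta(A/K_m)-C$.
\end{thm}

\begin{thm}\label{thm:transfer}
Suppose that $\Sel(K_1,A[2^\infty])$ has corank one and $z(1)=0$. For every $M$ there is an $n$ with the following property. Let $d_1,\dots,d_n\neq1$ be pairwise coprime and neutral, with all prime factors split in $K_1$. Suppose $z(d)\ne0$ for every non-empty subproduct $d$. Then some such $d$ satisfies $2\ind(z(d))-\delta(A^d/K_1)\ge M$.
\end{thm}

\subsection{The deformation}
Let $K=K_m$. Let $P$ be a finite set of primes outside $S$ which split in $K$; it is empty for Theorem \ref{thm:bound}. For $\ell\in P$ choose $\fl\mid\ell$ and a generator $\pi_\ell\in\cO_{F,S}$ of $\ell$. Let $h_K$ be the class number, $w_K$ the number of roots of unity, and $e=h_Kw_K$. If $\fa^{h_K}=(\alpha)$, put $\beta(\fa)=(\alpha/\bar\alpha)^{w_K}$.

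Let $\fr$ be a split prime of norm $\equiv1\bmod 2^i$. The discrete logarithm of $\beta(\fa)$ modulo $\fr$ defines a ring class character with values in $\Z/2^i$. It maps inertia at $\fr$ onto $e\Z/2^i$. A tame generator $\tau_\fl$ at $\fl$ moves the roots of $\beta(\fl)$, and fixes those of $\beta(\fa)$ for $\fa$ prime to $\ell$.

For each $i$, choose by Chebotarev's theorem first $\fr_1$ and then $\fr_2$, with Frobenius elements sufficiently close to $\gamma_0\prod_\ell\tau_\fl$ and to $\gamma_0$. Both act on $E[2^i]$ as $g_0$. The resulting characters $\psi_1,\psi_2$ are trivial above $S$ and satisfy
\[
\psi_1(\fl)=e,\qquad\psi_2(\fl)=0,\qquad\psi_1(\fr_2)=\psi_2(\fr_1)=0 .
\]
Put $O=\Z_2[\varpi]$ with $\varpi^2=2$, $\Lambda=O[[t]]$, and $\psi=(1+t)^{\psi_1}(1+5t)^{\psi_2}$.

We pass to the limit in $i$ along a non-principal ultrafilter; compare \cite{Swe}. For a fixed number of auxiliary primes and a fixed finite quotient of $\Lambda$, the Galois cohomology groups have bounded order. So they, and minimal free models of the cochain complexes, are constant for almost all $i$. In the limit we get perfect complexes over $\Lambda$ which satisfy base change and Poitou--Tate duality. Their classes are represented by cocycles on $\prod_iG_K$. From now on $\fr_1$, $\fr_2$ and $\psi$ denote the limiting objects.

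The numbers $1+t$ and $1+5t$ are both roots of unity only if $t=0$. Hence:
\begin{equation}\label{eq:tau}
\parbox{0.85\textwidth}{for every height one prime $\fp\ne(t)$ of $\Lambda$, some $\tau$ in the inertia group at $\fr_1$ or $\fr_2$ has $\psi(\tau)^2-1\notin\fp$.}
\end{equation}

\subsection{Selmer complexes and derived classes}
By (tors), there is a stable $O$-lattice $\cT\supset T_2A$ such that Galois acts trivially on $\cT/\varpi$. It is the midpoint of the edge given by a $2$-isogeny. Let $d$ be a neutral product of primes in $P$, and put $\mathbb T=\cT\otimes\Lambda(\psi\chi_d)$.

At the primes above $d$, and at $\fr_j,\bar\fr_j$, the local cohomology of $\mathbb T$ is finite. Above $d$, inertia acts by $-1$ and $\psi(\fl)\not\equiv1\bmod\varpi$. At $\fr_j$, inertia acts non-trivially modulo $\varpi$. At a point of characteristic zero where it acts trivially, Frobenius acts as $g_0$ times a root of unity.

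Let $K^{(i)}$ be generated over $K$ by $E[2^{i+1}]$, the fields of $\psi_1,\psi_2$ at stage $i$, and the square roots of the $S$-units of $F$ and of the $\pi_\ell$. Put $\mathcal N=\prod_iG_{K^{(i)}}$. A \emph{Kolyvagin prime} $\lambda$ is a sequence of primes of $F$ whose Frobenius elements approximate $c\sigma$ for some $\sigma\in\mathcal N$. At such a prime $H^1(K_\lambda,\mathbb T)=H_f\oplus H_s$, where the unramified and transverse parts are free of rank two and dual to each other. Given $\sigma$ and a fixed set of ramified primes, we can choose $\lambda$ so that localization to $H_f$ is
\[
e_\sigma(x)=x\bigl((c\sigma)^2\bigr)=x(\sigma)+x(c\sigma c).
\]

For a finite set $n$ of Kolyvagin primes, let $\mathsf C(n)$ be the Selmer complex \cite{Nek06} with the following local conditions: $H^1_f(K_w,\cT)\otimes\Lambda$ above $S$; transverse at $n$; relaxed above $d$ and at $\fr_j,\bar\fr_j$; unramified elsewhere. Every local condition used at a Kolyvagin prime includes the part in degree zero. After localization at a height one prime, $\mathsf C(n)$ is self-dual for the Weil pairing twisted by $c$, as in \cite{How}.

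Apply Kolyvagin's derivative construction to the CM points of conductor $nd\fr_1\bar\fr_1\fr_2\bar\fr_2$, and sum against $\psi\chi_d$. After multiplication by a constant, this gives classes $\kappa_n\in H^1(\mathsf C(n))$. The constant kills the torsion of Lemma \ref{lem:image} and the component groups above $S$, so it is independent of $K$, $d$ and $n$. We use two standard properties \cite[\S\S4--5]{Nek07}, \cite[\S1.7]{How}.
\begin{itemize}
\item The localizations of $\kappa_n$ in $H_f$ and of $\kappa_{n\lambda}$ in $H_s$ correspond under an isomorphism $H_f\simeq H_s$.
\item At $t=0$, the class $\kappa=\kappa_\emptyset$ is the Kummer class of $y_m$ (or of $z(d)$), times the constant and two Euler factors of the form $\pm\tr(g_0)\pm2\neq0$.
\end{itemize}

\subsection{The divisibility}
Let $\fp$ be a height one prime of $\Lambda$. Let $R$ be the completion of $\Lambda_\fp$, and $W=\mathrm{Frac}(R)/R$. Let $X(n)$ be the torsion submodule of $H^2(\mathsf C(n)_R)$. The \emph{content} of an element of a free $R$-module is the largest power of $\fp$ dividing it. We write $v_\fp$ for its exponent.

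\begin{prop}\label{prop:div}
Suppose that $\Sel(K,A^d[2^\infty])$ has corank one and $\kappa\neq0$. Then
\[
2v_\fp(\kappa)-\len X(\emptyset)\ \ge\ \begin{cases}0&\text{if }\fp\ne(\varpi),\\-C&\text{if }\fp=(\varpi).\end{cases}
\]
\end{prop}
\begin{proof}
Specializing at $t=0$ shows that $H^1(\mathsf C(\emptyset))$ has rank one, and that $X(\emptyset)=0$ for $\fp=(t)$. So let $\fp\neq(t)$, with $\tau$ as in \eqref{eq:tau}. Then $H^1(\mathsf C(n)_R)$ is free. Call $n$ \emph{admissible} if this module has rank one, $\kappa_n\ne0$, and $2v_\fp(\kappa_n)-\len X(n)$ has the same value as for $n=\emptyset$. Choose an admissible $n$ with $\len X(n)$ minimal. It suffices to bound this length. Let $y$ generate $H^1(\mathsf C(n)_R)$. By duality,
\[
\mathcal M:=H^1(\mathsf C(n)\otimes W)=Wy\oplus X',\qquad \len X'=\len X(n).
\]

\emph{Step 1: adding a prime.} Let $\lambda$ be a Kolyvagin prime with $\mathrm{loc}_\lambda y\neq0$, and put $a=v_\fp(\mathrm{loc}_\lambda y)$. Let $\mathsf C^\lambda$ be the complex with condition $H_f\oplus H_s$ at $\lambda$. Its $H^1$ has rank two. Its $H^2$ is dual to the kernel of $\mathrm{loc}_\lambda$ on $\mathcal M$, which has finite length $k$. The first property of the derived classes shows that $H^1(\mathsf C(n\lambda)_R)$ has rank one. Its generator $y'$ has non-zero localization in $H_s$; let $a'$ be the exponent of its content. Let $j$ be the length of $H^1(\mathsf C^\lambda)/\langle y,y'\rangle$. Consider the exact sequence
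\[
H^1(\mathsf C^\lambda)\to H_s\to H^2(\mathsf C(n)_R)\to H^2(\mathsf C^\lambda)\to0 .
\]
The first map has image of rank one and content $\fp^{a'-j}$. The map from $H_s$ to the free quotient of $H^2(\mathsf C(n)_R)$ is dual to $\mathrm{loc}_\lambda$, so it has cokernel of length $a$. Thus $k=\len X(n)+a-a'+j$. By symmetry, $k=\len X(n\lambda)+a'-a+j$. Therefore
\[
\len X(n\lambda)=\len X(n)+2(a-a')\le2k-\len X(n).
\]
Since $v_\fp(\kappa_n)+a=v_\fp(\kappa_{n\lambda})+a'$, the set $n\lambda$ is admissible.

Suppose that $\mathrm{loc}_\lambda y\wedge\mathrm{loc}_\lambda x\ne0$ in $W$ for some $x\in\mathcal M$. Then the image of $X'$ in $W^2/\mathrm{loc}_\lambda(Wy)$ has length $>a$. So $k<\len X(n)$, which contradicts minimality. Hence
\begin{equation}\label{eq:wedge}
\epsilon(y)\wedge\epsilon(x)=0\qquad\text{for all }x\in\mathcal M
\end{equation}
whenever $\epsilon=e_\sigma$. The $e_\sigma$ form an additive group and \eqref{eq:wedge} is quadratic in $\epsilon$. By polarization, \eqref{eq:wedge} holds on their $R$-span $Y\subset\Hom(\mathcal M,\cT\otimes W)$.

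\emph{Step 2: the exponent.} Conjugating $\sigma$ by $\tau$ multiplies the two terms of $e_\sigma$ by $\psi(\tau)$ and $\psi(\tau)^{-1}$. So $Y$ is the span of the maps $x\mapsto x(\sigma)$, $\sigma\in\mathcal N$. These maps have no common kernel, because $\tau$ is central in $\prod_i\Gal(K^{(i)}/K)$ and $\psi(\tau)-1$ is a unit. Moreover, $Y$ is stable under the algebra generated by $G_K$ in $\mathrm{End}(\cT\otimes R)$. This algebra contains $\varpi^b\,\mathrm{End}(\cT\otimes R)$ for a constant $b$. Hence $Y\supset\varpi^b\Hom(\mathcal M,\cT\otimes W)$. By \eqref{eq:wedge}, $\varpi^{2b}X'=0$. This settles the case $\fp\ne(\varpi)$.

\emph{Step 3: the number of generators.} Let $\fp=(\varpi)$, with residue field $\Bbbk$. Let $V$ be the space of classes in $H^1(K,\Bbbk(\psi))$ satisfying our local conditions outside $S$. Let $V'\subset V$ consist of those that vanish above $S$. Galois acts trivially on $\cT/\varpi$, so
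\[
V'\otimes\cT/\varpi\ \subset\ \mathcal M[\varpi]\ \subset\ V\otimes\cT/\varpi,\qquad\dim V/V'=O(1).
\]
If $0\neq h\in V'$, some $\epsilon\in Y$ is non-zero both on $h$ and on $y\bmod\varpi$. Then \eqref{eq:wedge} fails for some $x\in h\otimes\cT/\varpi$. So $V'=0$, and $X'$ has $O(1)$ generators.
\end{proof}

We express this as the integrality of a function. Choose a Kolyvagin prime $\lambda_0$ and a primitive linear form on $\cT$. Localization at $\lambda_0$ gives a linear form $\rho$ on $H^1(\mathsf C(\emptyset))$. At $\lambda_0$, replace $H_f$ by the sum of the kernel of the linear form and its annihilator in $H_s$. Let $\Delta$ be the determinant of the resulting complex. The two exact triangles relating it to $\mathsf C(\emptyset)$ give
\[
v_\fp(\Delta)=\len X(\emptyset)+2v_\fp(\rho(y))
\]
when $\rho(y)\ne0$. Put $\vartheta=\rho(\kappa)$ and $u=\vartheta^2/\Delta$. Up to $\Lambda^\times$, the element $u$ does not depend on $\rho$. Proposition \ref{prop:div} says that
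\begin{equation}\label{eq:u}
u\in\varpi^{-C}\Lambda .
\end{equation}

Now set $t=0$, and choose $\rho$ non-zero on a generator $y_0$ of the compact Selmer group of $A^d/K$ modulo torsion. Poitou--Tate duality gives
\[
\ord\Delta(0)=\delta(A^d/K)+2\ord\rho(y_0)+O(1).
\]
Here $\sha$ is taken modulo its divisible part. The Tamagawa numbers above $d$ arise from the relaxed conditions. The error comes from torsion, from the primes $\fr_j$, and from replacing $\cT$ by $T_2A\otimes O$; only the places above $S\infty$ and $\lambda_0$ contribute to this last change. Consequently, if the Heegner point $z$ (that is, $y_m$ or $z(d)$) is non-zero, then
\begin{equation}\label{eq:u0}
\ord u(0)=2\ind(z)-\delta(A^d/K)+O(1).
\end{equation}
Theorem \ref{thm:bound} follows from Theorem \ref{thm:Kol}, \eqref{eq:u} and \eqref{eq:u0}, with $d=1$.

\subsection{Proof of Theorem \ref{thm:transfer}}
Take $K=K_1$, and let $P$ be the set of primes dividing $d_1\cdots d_n$. Choose $\sigma$ fixing $K^{\mathrm{ab}}(E[2^\infty])$, and a linear form, so that $\rho$ is non-zero on the Selmer group of $A/K$. For $\sigma$ one can use a commutator with a homothety. These choices do not depend on $P$. So for $d=1$ we have $\Delta_1(0)\neq0$, with valuation bounded independently of $P$. Also $u_1(0)=0$, because $z(1)=0$.

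For $I\subset P$, let $G_I=\{\pm1\}^I$, with the tautological character $(\chi_{\pi_\ell})_{\ell\in I}$. The CM points of conductor $I$ give $\vartheta_I\in\Lambda[G_I]$. We also define $\Delta_I\in\Lambda[G_I]$, with two changes to the local conditions.

First, for $w\mid2$, let $K_w'$ be the maximal multiquadratic extension of $K_w$. Use a fixed free $O[\Gal(K_w'/K_w)]$-submodule of finite index in $A(K'_w)\otimes O$. At the other places above $S$, use $0$. Second, use the strict condition at $\fr_1$. The complex is then represented by a square matrix over $\Lambda[G_I]$, and $\Delta_I$ is its determinant. At a neutral character, these changes multiply $\Delta$ by a unit and a fixed power of $\varpi$. So \eqref{eq:u} and \eqref{eq:u0} remain valid.

The norm relations and the localization triangles show that $\vartheta_P$ and $\Delta_P$ project in $\Lambda[G_I]$ to
\[
\vartheta_I\prod_{\ell\notin I}\mathsf e_\ell\qquad\text{and}\qquad\Delta_I\prod_{\ell\notin I}\mathsf E_\ell ,
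\]
for suitable bases. Here $\mathsf e_\ell$ and $\mathsf E_\ell$ are Euler factors, which we lift to $\Lambda[G_P]$. Put $s=(1+t)^e$. Modulo $\varpi$ and the augmentation ideal, they are units times $(s-1)^2$ and $(s-1)^4$. Let $a$ be the $t$-order of $(s-1)^4$ modulo $\varpi$; it depends only on $K$. Put
\[
\mathcal A=O[[t,w]]/(t^{2a}w-\varpi).
\]
This is a compact local ring with residue field $\mathbb F_2$. Let $\mathfrak M$ be its maximal ideal.

Identify $x\in\{0,1\}^P$ with its support $I$, and with the character of $G_P$ that is non-trivial exactly on the factors in $I$. Call a function $\{0,1\}^P\to\mathcal A$ \emph{slow} if, in its multilinear expansion, the coefficient of $\prod_{\ell\in J}x_\ell$ lies in $\mathfrak M^{\#J}$ for every $J$. Products of slow functions are slow. We claim that
\[
F_1=\frac{\vartheta_P(x)}{\prod_{P}\mathsf e_\ell(x)},\qquad F_2=\frac{\Delta_P(x)}{\prod_P\mathsf E_\ell(x)},\qquad F_3=\prod_{\ell\in I}\frac{\mathsf E_\ell(x)}{\mathsf e_\ell(x)^2}
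\]
are slow. The coefficient for $J$ depends only on the values at subsets of $J$. There $F_2=\Delta_J(x)/\prod_J\mathsf E_\ell(x)$. The numerator is a polynomial over $\Lambda$ in the $2x_\ell$. Each $\mathsf E_\ell(x)/t^a$ is a polynomial over $\mathcal A$ in the $2x_{\ell'}/t^a$ with unit constant term. So the coefficient lies in $(2/t^{2a})^{\#J}\mathcal A\subset\mathfrak M^{\#J}$. The same argument applies to $F_1$. Each factor of $F_3$ has the form $1+x_\ell(U_\ell-1)$, where $U_\ell$ is a unit whose coefficient for $J$ lies in $\mathfrak M^{2\#J}$. This proves the claim.

Restrict the $F_j$ to the cube of subproducts of $d_1,\dots,d_n$. They remain slow, so modulo $\mathfrak M^N$ they have degree $<N$. Colour each subset of $\{1,\dots,n\}$ of size $<N$ by its three coefficients modulo $\mathfrak M^N$. Colour $\{j\}$ also by the square class of the $S$-unit $d_j/\prod_{\ell\mid d_j}\pi_\ell$. Suppose $n$ is large in terms of $N$. By Ramsey's theorem there is a homogeneous set of size $2^k$, where $k$ is so large that $\binom{2^k}{j}\in\mathfrak M^N$ for $0<j<N$. Let $d$ be the corresponding subproduct. Its character is $\chi_d$, and $F_j(d)\equiv F_j(1)\pmod{\mathfrak M^N}$.

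We have $u_d=F_1(d)^2/(F_2(d)F_3(d))$. Let $\|\cdot\|$ be the Gauss norm on a fixed circle $|t|=\varrho$, where $|\varpi|<\varrho^{2a}<1$. Elements of $\mathfrak M^N$ have norm at most $\varrho_1^N$ for some $\varrho_1<1$. Since $\|\Delta_1\|\ge|\Delta_1(0)|$, for large $N$ we get
\[
\|u_d-u_1\|\le\varrho_1^N\,|\Delta_1(0)|^{-2}.
\]
By \eqref{eq:u}, both $u_d$ and $u_1$ lie in $\Lambda[1/2]$. The maximum principle therefore bounds $|u_d(0)|=|u_d(0)-u_1(0)|$ by the same quantity. Now take $N$ large and apply \eqref{eq:u0}. \qed

\section{Heegner points as Fourier coefficients}
\subsection{The data}\label{sec:data}
Assume (sgn). If $E$ is isogenous to a curve with full rational $2$-torsion, replace $E$ by that curve. Otherwise, one of $E$ and its $2$-isogenous curve has positive discriminant at the real place of $c$, and we replace $E$ by it. In either case $c$ acts trivially on $E[2]$.

By Theorem \ref{thm:FH}, choose a totally negative $D$ such that $w(E/F(\sqrt D))=-1$ and $E^D$ has analytic rank $\le1$. We may take $F(\sqrt D)$ ramified at an odd prime of good reduction. Enlarge $S$ so that $D$ is an $S$-unit. Choose a neutral $m_0\ne1$ such that $E^{m_0}$ has analytic rank $\le1$. Put
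\[
K=F(\sqrt D),\qquad L=K(E[2]),\qquad\Gamma=\Gal(L/F).
\]
Enlarge $S$ again so that it contains the primes of $m_0$ and $\cO_{L,S}$ is principal. We use three Heegner data. The points $z(d)$ refer to $(E,D)$, the points $y_m$ to $(E^D,D)$, and the points $y_m'$ to $(E^{m_0},Dm_0)$. Their heights involve the derivatives of
\begin{equation}\label{eq:three}
L(E^d,s)L(E^{Dd},s),\qquad L(E^m,s)L(E^D,s),\qquad L(E^{m_0},s)L(E^{Dm},s).
\end{equation}

Choose neutral $m_1,m_2\ne1$ with $y_{m_1}\neq0$ and $y'_{m_2}\neq0$. Choose $\sigma$ fixing $K(\sqrt{m_0},\sqrt{m_1},\sqrt{m_2},E[2^\infty])$, such that neither Kummer cocycle vanishes at $(c\sigma)^2$. This is possible because each cocycle maps the group of such $\sigma$ onto a lattice. For each $i$ choose a prime $\fs=\fs_i$ whose Frobenius is close to $c\sigma$, with the approximation improving as $i$ grows. Evaluation at the square of Frobenius, followed by a fixed linear form, gives a homomorphism $A(\mathbb F_{\fs^2})\to A[2^i]\to\Z/2^i$ for each of the last two data.

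Until \S\ref{sec:end}, we add $\fs$ to $S$, so that neutral elements are also squares at $\fs$. Let $a(m)$ and $a'(m)$ in $\Z/2^i$ be the images of the reductions of $y_m$ and $y'_m$. They are defined up to sign. The valuations of $a(m_1)$ and $a'(m_2)$ are bounded as $i\to\infty$. Every assertion below involves finitely many sizes of products of primes, and is made for almost all $i$ with respect to an ultrafilter. We treat $a$, writing $(A,D)$ for its datum. The same arguments apply to $a'$.

\subsection{Forms of weight $3/2$}
Consider a holomorphic automorphic form $h$ of parallel weight $k$ on $\mathrm{SL}_2(\A_F)$ or on its double cover. We write its $\xi$-th Fourier coefficient at $\mathrm{diag}(\bt,\bt^{-1})$, for a finite idele $\bt$, as $\omega(\bt)|\bt|^kh(\xi,\bt)$. Here $\omega$ is the character occurring in the Weil representation. Thus the theta series of a Schwartz function $\Phi$ has $h(\xi,\bt)=\sum_{Q(x)=\xi}\Phi(\bt x)$. The \emph{index} of $(\xi,\bt)$ is the ideal of $\cO_{F,S}$ generated by $\xi\bt^2$.

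We use three operations. We may replace $\xi$ by $\pi\xi$ with $\pi$ totally positive. We may impose congruence conditions on $\xi\bt^2$ at finitely many primes. We may multiply by the form $\theta$ of weight $1/2$, which gives
\[
(h\theta)(\xi,\bt)=\sum_{x\in F,\ \bt x\text{ integral}}h(\xi-x^2,\bt).
\]
If $h$ has integral coefficients, this is congruent to $h(\xi,\bt)$ modulo $2$.

\begin{lem}\label{lem:theta}
There is a form $h$ of weight $3/2$ with integral coefficients, spherical outside $S$, with the following properties. It is supported on the pairs with $\xi$ totally positive and $\xi\bt^2$ integral and in $\cO_v^{\times2}$ for all $v\in S$. The index of such a pair is $m\fa^2$ with $m$ neutral, and
\[
h(\xi,\bt)\equiv\pm\,b_m(\fa)\,a(m)\pmod{2^i}.
\]
The sign depends only on $\xi$ and the components of $\bt$ at $S$. The integers $b_m(\fa)$ are multiplicative in $\fa$. For $\ell\nmid m$, every $b_m(\ell^j)$ is odd, and $b_m(\ell)=a_\ell(A)-\eta_m(\ell)$.
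\end{lem}
\begin{proof}
Let $B'$ be the totally definite algebra obtained from $B$ by changing the invariants at $\fs$ and at the split real place. The supersingular points of $X_U$ modulo $\fs$ form the double coset space of $B'^\times/F^\times$ of level $U'$. Here $U'=U$ away from $\fs$, and $U'_\fs$ is the image of the units of the maximal order. Reduction of CM points is given by the natural map of double cosets \cite[\S3.1]{CV}. Composing $f$ with our homomorphism gives a Hecke eigenfunction modulo $2^i$ on this space. Lift it to a $\Z$-valued function $\phi$.

Let $h$ be the theta lift of $\phi$ for the trace zero elements of $B'$, with $Q(x)=x^2/D$. Outside $S$, take $\Phi_v$ to be the characteristic function of the standard lattice. At $v\in S$, take the characteristic function of $\{ukx_vk^{-1}\}$, where $k\in U'_v$ and $u$ runs over an open and closed set of representatives for $\cO_v^\times/\pm1$. At $\fs$ we choose any $x_\fs$ with $x_\fs^2=D$; it is not $U'_\fs$-conjugate to $-x_\fs$.

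The vectors with $Q(x)=\xi$ form one orbit under $B'^\times$, with stabilizer $K_m^\times$. So $h(\xi,\bt)$ is a sum of $\phi$ over torus orbits, each counted once. At $v\in S$ exactly one local orbit occurs. Outside $S$, the orbits that occur are those of conductor dividing $\fa$. The Hecke relations express the sum over an orbit as an integer multiple of the sum in conductor $1$, which is $\pm a(m)$. For $\ell\nmid m$, the multipliers $s_j$ in conductor $\ell^j$ satisfy
\[
s_0=1,\quad s_1=a_\ell-1-\eta_m(\ell),\quad s_2=a_\ell s_1-\mathrm N\ell+\eta_m(\ell),\quad s_{j+1}=a_\ell s_j-\mathrm N\ell\,s_{j-1}\ \ (j\ge2).
\]
By (tors), $a_\ell$ is even. So $s_j$ is even for $j\ge1$, and $b_m(\ell^j)=s_0+\dots+s_j$ is odd.
\end{proof}

\begin{lem}\label{lem:GL2}
Let $H$ be a form of weight $2$ with integral coefficients, spherical outside a finite set $\Sigma\supset S$. Suppose that $H\bmod2$ is supported on the pairs for which $\xi\bt^2$ lies in a fixed coset of $\prod_{v\in S}\cO_v^{\times2}$ and is a unit at $\Sigma\setminus S$. Suppose that on these pairs it is a function $\bar H$ of the index; put $\bar H(\fm)=0$ if $\fm$ is not such an index. Then there is a linear form $\mu$ on a Hecke algebra of Hilbert modular forms of weight $2$, unramified outside $\Sigma$, such that
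\[
\mu(T_\fm\langle\mathfrak b\rangle)\equiv\bar H(\fm)\pmod2\qquad(\fm,\mathfrak b\text{ prime to }\Sigma).
\]
Each of these values is $0$ or, up to sign, a coefficient of $H$ of index $\fm$.
\end{lem}
\begin{proof}
Take a compact open $\mathcal K\subset\mathrm{GL}_2(\A_{F,f})$, maximal outside $\Sigma$ and small at $\Sigma$. By Chevalley's theorem on units, we may assume that each totally positive unit in $\det\mathcal K$ is the square of a unit lying in $\mathcal K$. Then $H$ extends to a $\mathcal K$-invariant form on $\mathrm{GL}_2(\A_F)$ whose support has finite determinants in $F_+^\times\det\mathcal K$.

Let $\widetilde H$ be the sum of its translates by central ideles $z_j$, where the $z_j^2$ represent the squares modulo $F^\times_+\det\mathcal K$. The Fourier coefficient of $\widetilde H$ at $z\,\mathrm{diag}(y,1)$ is $\pm H(\xi,(zz_j)^{-1})$ if $(zz_j)^2y\in\xi\det\mathcal K$. It is $0$ if there is no such $j$. Define $\mu(T)$ as the sum of the coefficients of $T\widetilde H$ at $\mathrm{diag}(y,1)$, where $y$ runs over representatives of the allowed square classes at $\Sigma$. For given $\fm$ at most one $y$ contributes, since a neutral unit is a square.
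\end{proof}

This construction is linear in $H$. It also applies if, at one prime $q\notin\Sigma$, the form $H$ transforms under $\Gamma_0(q)$ by the Legendre character. We then take $\mathcal K_q$ of type $\Gamma_1(q)$ and include $U_q$ in the Hecke algebra. The construction commutes with the Hecke operators of $\mathrm{SL}_2$ at $q$.

Let $\tr$ and $\det$ be the trace and determinant of the $2$-adic Galois representations attached to the eigenforms \cite{Car,Tay}. They take values in the Hecke algebra tensored with $\overline\Q_2$. We have
\begin{equation}\label{eq:trace}
\tr(g)\tr(g')=\tr(gg')+\det(g')\tr(gg'^{-1}),
\end{equation}
and multiplication by $\det(g')$ does not change $\mu$ modulo $2$. By Chebotarev's theorem, if $\bar H$ vanishes at the unit ideal and at all primes, then $\bar H=0$.

\subsection{Congruences}
Call $y$ a \emph{split product} if it is a squarefree product of primes outside $S$ that split completely in $L$. Choose a totally positive generator $Y$ of $y$, neutral if $y$ is. Let $h_y(\xi,\bt)$ be $h(Y\xi,\bt)$, restricted to the indices prime to $y$. If $y\ell$ is neutral for a prime $\ell$, then $\ell$ splits in $L$, because $L/F$ is multiquadratic and unramified outside $S$.

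If $y$ is not neutral, put $\Theta_y=0$. Otherwise, the ternary form $Q/Y$ is the sum of $x^2$ and a multiple of the norm form of $K_y$. Take the theta series of $x^2$ with the harmonic polynomial $\mathrm N_{F/\Q}(x)$ and a Schwartz function $\Phi$. In the normalization of $h_y$, its coefficients are
\[
\sum_{x^2=\xi}\eta_y(\bt x)\,|\bt x|^{-1}\,\Phi(\bt x).
\]
Choose $\Phi$ standard outside $Sy$, and equal to $\frac12\eta_y(u)|u|h_y(1,u)$ at $Sy$. Call the resulting form $\Theta_y$. It is supported on square indices. The coefficients of $h_y-\Theta_y$ of index $1$ vanish, and those of index $\fa^2$ are congruent modulo $2^i$ to
\begin{equation}\label{eq:square}
\pm\bigl(b_y(\fa)-\eta_y(\fa)\mathrm N\fa\bigr)\,a(y).
\end{equation}

\begin{lem}\label{lem:primes}
Let $j<i$. If $2^j\mid a(y\ell)$ for every prime $\ell\nmid y$ with $y\ell$ neutral, then $2^j\mid h_y-\Theta_y$.
\end{lem}
\begin{proof}
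Otherwise, divide $h_y-\Theta_y$ by the exact power of $2$ dividing it, and multiply by $\theta$. Lemma \ref{lem:GL2} applies to the result. Its reduction is non-zero, but vanishes at the unit ideal and at all primes. This is impossible.
\end{proof}

Let $m\ne1$ be a neutral split product with $y_m\neq0$. The Birch--Swinnerton-Dyer quotient is invariant under isogeny \cite[\S2.1]{DD10}. Applying this to $\mathrm{Res}_{K_m/F}A\sim A\times A^{Dm}$ gives $\delta(A/K_m)=\delta(A^{Dm}/F)+O(1)$. Each prime of $m$ has Tamagawa number $4$ on $A^{Dm}$. So Theorem \ref{thm:bound} gives
\begin{equation}\label{eq:lower}
2\ind(y_m)\ \ge\ 2\nu(m)+\dim\Sel_2(A^{Dm}/F)-C .
\end{equation}
The constant is that of the set $S$ before $\fs$ was added. Define
\[
J=\min_{N\geq 1}\ \lim_i\ \min_{1\le\nu(m)\le N}\bigl(\ord a(m)-\nu(m)\bigr),
\]
where $m$ runs over neutral split products and the limit is along the ultrafilter. By \eqref{eq:lower}, the quantities being minimized are bounded below. By Lemma \ref{lem:primes} with $y=1$, and the choice of $m_1$, they are not all infinite. So $J$ is an integer and the minimum is attained. For a split product $m\neq1$, put
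\[
\bar a(m)=a(m)/2^{J+\nu(m)}\bmod 2
\]
if $m$ is neutral, and $\bar a(m)=0$ otherwise. Call $m$ a \emph{witness} if $\bar a(m)=1$. By Lemma \ref{lem:primes}, the form
\[
g_y=(h_y-\Theta_y)/2^{J+\nu(y)+1}
\]
is integral. Let $\mu_y$ be the linear form attached to $g_y\theta$. Let $\mathcal G_y$ be the Galois group of the maximal multiquadratic extension of $L$ unramified outside $Sy$.

\begin{lem}\label{lem:frob}
\begin{enumerate}
\item The value $\bar a(y\ell)$ depends only on the Frobenius in $\mathcal G_y$ of a prime of $L$ above $\ell$.
\item Suppose $y$ is a witness and $\gamma\in G_F$ has $\det(1-\gamma\mid T_2E)\equiv2\pmod4$. Then $y\ell$ is a witness whenever the Frobenius of $\ell$ is close to $\gamma^2$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\bar a(y\ell)\equiv\mu_y(T_\ell)$. Suppose that $\ell'$ splits in $L$ and $y\ell\ell'$ is neutral. Then $\ell$ splits in $L$ too, so $2^{J+\nu(y)+2}$ divides $a(y\ell\ell')$. Hence $\mu_y(\tr(g)\tr(g'))\equiv0$ for all $g\in G_F$ and $g'\in G_L$. By \eqref{eq:trace}, $\mu_y(\tr(gg'^2))\equiv\mu_y(\tr g)$. This proves (1).

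For (2), let $\ell_0$ have Frobenius close to $\gamma$. Then $\tr(\gamma^2)$ is approximated by $T_{\ell_0^2}-\mathrm N\ell_0\langle\ell_0\rangle$, and $\mu_y(1)\equiv0$. By \eqref{eq:square},
\[
\mu_y(\tr\gamma^2)\equiv\tfrac12\bigl(a_{\ell_0}-\eta_y(\ell_0)(1+\mathrm N\ell_0)\bigr)\equiv\tfrac12\det(1-\gamma)\equiv1\pmod 2.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:flip}
Let $yq$ be a split product, with $q$ prime. Let $\tau,\varphi\in G_L$ be a tame inertia generator and a Frobenius at a prime above $q$, and let $g\in G_L$. Suppose that primes above $\ell$ and $\ell'$ have Frobenius $g$ and $\tau g$ in $\mathcal G_{yq}$, and that a prime above $\ell''$ has Frobenius $\varphi g$ in $\mathcal G_y$. Then
\[
\bar a(yq\ell)+\bar a(yq\ell')=\bar a(y\ell'').
\]
\end{lem}
\begin{proof}
Choose a prime $v\nmid Syq$ and a quadratic character $\chi$, ramified at $v$ and unramified outside $Sv$, with $\chi(q)=1$. After changing $g$ by inertia at $v$, assume $\chi(g)=-1$. By Lemma \ref{lem:frob}(1), we may take the three Frobenius elements arbitrarily close to $g$, $\tau g$ and $\varphi g$.

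Let $h'$ be the part of $g_y$ with index $\fm$ prime to $v$ and $\chi(\fm)=-1$. Neither $\fm$ nor $q\fm$ is then a square, so $\Theta_y$ does not contribute to $h'$. Let $\pi$ be a totally positive generator of $q$, and put $h''(\xi,\bt)=h'(\xi/\pi,\bt)$. The form $H=h''\theta$ transforms under $\Gamma_0(q)$ by the Legendre character. Let $\mu$ be its linear form.

Every eigenform occurring here is a principal series at $q$, with one unramified character and one character whose restriction to the units is the Legendre character. By local-global compatibility, in a suitable basis
\[
\tau=\mathrm{diag}(1,-1),\qquad\varphi=\mathrm{diag}(\alpha,\beta),
\]
where $\alpha$ is the eigenvalue of $U_q$. A direct calculation gives
\begin{equation}\label{eq:skein}
\frac12\Bigl(\frac\alpha\beta-1\Bigr)\bigl(\tr g-\tr\tau g\bigr)=\frac{\alpha^2\tr g-\alpha\tr\varphi g}{\det\varphi}.
\end{equation}

The operator $\mathcal U=U_q^2\langle q\rangle^{-1}$ has eigenvalue $\mathrm Nq\cdot\alpha/\beta$, and is a Hecke operator for $\mathrm{SL}_2$. On coefficients of integral index, it multiplies $\bt$ by a uniformizer $\varpi_q$, up to a fixed sign. If $\xi\bt^2$ and $(\xi-x^2)\bt^2\varpi_q$ are integral at $q$, then so is $\bt x$. Hence $\mathcal U$ passes through $\theta$:
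\[
(\mathcal U/\mathrm Nq-1)H=H_1\theta,\qquad H_1(\xi,\bt)=\pm\frac{h''(\xi,\bt\varpi_q)}{\mathrm Nq}-h''(\xi,\bt)
\]
for integral indices.

We claim that $H_1\equiv0\pmod2$. At index $\fn$, the two terms are coefficients of $h'$ of indices $\fn q$ and $\fn/q$. Suppose $\ord_q\fn$ is odd. By Lemma \ref{lem:theta}, the two terms are odd multiples of the same number, so $H_1$ is even there. Suppose $\ord_q\fn$ is even, and let $\fn_0\ne1$ be the squarefree part of $\fn$. Both terms are multiples of $a(yq\fn_0)/2^{J+\nu(y)+1}$. This is even, because $g_{yq}$ is integral. The claim follows.

Therefore $H_1\theta\equiv H_1\pmod4$. At a prime index $\ell\ne q$, the value of $H_1/2$ modulo $2$ is $\bar a(yq\ell)$. So $\mu$ applied to the left side of \eqref{eq:skein} is $\bar a(yq\ell)+\bar a(yq\ell')$ modulo $2$. The two terms on the right give the coefficients of $H$ of indices $q^2\ell$ and $q\ell''$. Modulo $2$, these are the coefficients of $h'$ of indices $q\ell$ and $\ell''$. The first is $0$ and the second is $\bar a(y\ell'')$.
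\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\subsection{Graphs}
Put $\mathcal C=\prod_{w\mid S}L_w^\times/L_w^{\times2}$, written additively. This group depends on $\fs_i$. Together with its $\Gamma$-action, its Hilbert pairing and the image of $\cO_{L,S}^\times$, it has only finitely many isomorphism types. So we may regard it as constant.

Consider a split product $y\neq1$, a prime $\fq_j$ of $L$ above each of its factors, and generators $\pi_j\in\cO_{L,S}$ of the $\fq_j$. Its \emph{graph} has a vertex for each $j$, with \emph{colour} the class $\alpha_j\in\mathcal C$ of $\pi_j$. It also records the quadratic residue symbols $(\sigma\pi_j/\fq_k)$ for $j\ne k$ and $\sigma\in\Gamma$. Reciprocity says that
\[
(\sigma\pi_j/\fq_k)\,(\sigma^{-1}\pi_k/\fq_j)=(\sigma\alpha_j,\alpha_k).
\]
So there is one free sign, called a \emph{bit}, for each pair of vertices and each $\sigma$. By Chebotarev's theorem, a new prime can have a generator with any prescribed square classes at finitely many places. Hence every graph is realized by primes.

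The \emph{contraction} of a bit replaces its two vertices by one vertex, carrying the colour and symbols of $\sigma\pi_j\cdot\pi_k$. A vertex of colour $0$ is called \emph{plain}; its symbols are symmetric. An \emph{edge} at a plain vertex means that the bit for $\sigma=1$ is $-1$. All bits at a plain vertex that are not mentioned are $+1$. Let $\iota$ be the operation of adding an isolated plain vertex.

\begin{prop}\label{prop:rules}
Each of $\bar a$ and $\bar a'$ has the following properties.
\begin{enumerate}
\item It depends only on the graph.
\item Flipping a bit changes its value by the value on the contraction.
\item It vanishes on the image of $\iota^{N_0}$, for some $N_0$.
\end{enumerate}
\end{prop}
\begin{proof}
By class field theory and Lemma \ref{lem:frob}(1), we may replace one prime by another whose generator has the same square classes above $S$ and above the remaining primes. Given two disjoint realizations of a graph, choose a third, one prime at a time. Its $j$-th generator should match the $j$-th generator of each given realization above $S$ and at the later primes of that realization. At the earlier new primes it should have the symbols prescribed by the graph. By reciprocity, both given realizations pass to the third by single replacements. This proves (1), and (2) is Lemma \ref{lem:flip}.

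For (3), let $\fq$ be an isolated plain vertex of a neutral $m$, with generator $\pi$. Put $m_\fq=\mathrm N_{L/F}(\pi)$, and let $P_0\in A(F)[2]$ be non-zero. The class $\chi_{m_\fq}\otimes P_0$ is trivial at $S\infty$ and at the other primes of $m$. The prime below $\fq$ splits in $F(A[4])$, and $Dm/m_\fq$ is a square there. So at this prime the class is the Kummer image of $P_0$ on $A^{Dm}$. Thus $N$ isolated plain vertices give $N$ independent elements of $\Sel_2(A^{Dm}/F)$. Now apply \eqref{eq:lower}.
\end{proof}

We compute with formal sums of graphs modulo the relations (2) and (3). Fix a power $\mathsf p\geq 2$ of $2$ with $\mathsf p>N_0$. Then $(1+\iota)^{\mathsf p}=1$. A \emph{long path} is a path with $\mathsf p$ edges whose interior vertices are new and plain.

\begin{lem}\label{lem:paths}
Attaching a pendant path with $k$ plain vertices multiplies a graph by $(1+\iota)^k$. Attaching a triangle with two new plain vertices multiplies it by $1+\iota+\iota^2$. Joining two vertices by a long path is the same as contracting them.
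\end{lem}
\begin{proof}
Flipping the edge of a leaf gives the factor $1+\iota$. Flipping the edge between the two new vertices of a triangle gives $(1+\iota)^2+\iota$. Let $G_k$ be $G$ together with a path of $k$ edges between two vertices, and let $G'$ be their contraction. Flipping the first edge gives $G_k=(1+\iota)^{k-1}G+G_{k-1}$, and $G_1=G+G'$. Finally, $\sum_{k<\mathsf p}(1+\iota)^k=\iota^{\mathsf p-1}=0$.
\end{proof}

\subsection{A common witness}
Let $Z$ be the group of $\Gamma$-coinvariants of $\mathcal C/\cO_{L,S}^\times=\mathcal G_1$. Call a graph \emph{balanced} if its total colour vanishes in $Z$. This property is preserved by flips and contractions.

\begin{lem}\label{lem:balanced}
Each of $\bar a$ and $\bar a'$ has a balanced witness.
\end{lem}
\begin{proof}
The total Frobenius of a neutral product lies in the subgroup generated by the squares in the Galois group of $F$ unramified outside $S\infty$. So its class in $Z$ is a sum of elements $\gamma^2$. The class of $\gamma^2$ in $Z$ depends only on the image of $\gamma$ in $\Gamma$, and it vanishes for $\gamma=c$. If $E[2]\subset E(F)$, then $\Gamma=\{1,c\}$ and we are done.

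Otherwise, $\Gamma$ has two further elements, and they act non-trivially on $E[2]$. Some $\gamma\in G_F$ acts non-trivially on the $2$-torsion of both $E$ and its $2$-isogenous curve. This means that $\det(1-\gamma)\equiv2\pmod4$. Since $K\cap F(E[4])=F$, such a $\gamma$ exists above each of the two elements. By Lemma \ref{lem:frob}(2), we can add the corresponding classes $\gamma^2$ to the total colour of any witness.
\end{proof}

A balanced graph can be given total colour $0$ in $\mathcal C$ without changing its values or its size modulo $\mathsf p$. Indeed, we may multiply a generator by an $S$-unit. We may also split a vertex into two vertices joined by a long path, one of any given colour $\alpha$, and then replace the prime of that vertex by its conjugate under $\sigma$. This changes the total colour by $(\sigma-1)\alpha$.

\begin{lem}\label{lem:common}
There is a graph $G$ with $\bar a(G)=\bar a'(G)=1$, whose total colour is $0$ and whose number of vertices is divisible by $\mathsf p$.
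\end{lem}
\begin{proof}
Let $k$ and $k'$ be maximal such that $\phi=\bar a\circ\iota^k$ and $\phi'=\bar a'\circ\iota^{k'}$ are non-zero on balanced graphs. Both functions satisfy Proposition \ref{prop:rules}(2), and on balanced graphs both are killed by $\iota$. Choose a graph of total colour $0$ on which $\phi=1$, and another on which $\phi'=1$.

There is a matrix over $\mathcal C$ whose row sums are the colours of the first graph and whose column sums are those of the second. If a function is non-zero on a contraction, then by (2) it is non-zero on one of the two graphs before contraction. So each of $\phi$ and $\phi'$ is non-zero on some graph whose vertices are coloured by the entries of this matrix.

Take a balanced coloured set $V$ of minimal size with this property. If $\phi$ depends on a bit of $V$, then $\phi$ is non-zero on some graph on the contracted set. By minimality, $\phi'$ vanishes on all graphs on that set. So $\phi'$ does not depend on the bit. Thus $\phi$ and $\phi'$ depend on disjoint sets of bits, and some graph $G_0$ has $\phi(G_0)=\phi'(G_0)=1$. We may assume that its total colour is $0$.

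By symmetry, suppose $k\ge k'$. Let $G_1=\iota^{k'}G_0$, with $n_1$ vertices. Attach $j$ triangles, and then enough leaves to make the size divisible by $\mathsf p$. This multiplies $G_1$ by
\[
U_j=(1+\iota)^{-n_1}\Bigl(1+\frac{\iota}{(1+\iota)^2}\Bigr)^j .
\]
For every $j$ we have $\bar a'(U_jG_1)=1$. The $U_j$ span $\mathbb F_2[\iota]/\iota^{N_0}$, and $\bar a(\iota^{k-k'}G_1)=1$. So $\bar a(U_jG_1)=1$ for some $j$.
\end{proof}

\subsection{The cube}
\begin{prop}\label{prop:cube}
For every $n$ there are pairwise coprime neutral split products $d_1,\dots,d_n\neq1$ such that $\bar a(d)=\bar a'(d)=1$ for every non-empty subproduct $d$.
\end{prop}
\begin{proof}
We build a graph in $n$ levels. Level $k$ contains a copy $G^{(k)}$ of the graph of Lemma \ref{lem:common}, with a chosen root. The generators of $G^{(k)}$ are squares at all earlier primes and their conjugates. Level $k$ also contains the interior vertices of a long path from each vertex of the earlier levels to that root. Every level has total colour $0$. By induction, every level has size divisible by $\mathsf p$. Let $d_k$ be the product of the primes in level $k$.

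Consider a non-empty set of levels, with highest member $k$. The long paths whose lower endpoint is absent are pendant. Their number is divisible by $\mathsf p$, so by Lemma \ref{lem:paths} they contribute the factor $1$. The other long paths contract all the remaining lower vertices into the root of $G^{(k)}$. These vertices have total colour $0$. By reciprocity, the contraction changes neither the colour of the root nor its symbols with the rest of $G^{(k)}$. The result is $G^{(k)}$, on which both functions equal $1$.
\end{proof}

\subsection{Conclusion}\label{sec:end}
Assume the hypotheses of Theorem \ref{thm:main}. They and the conclusion are invariant under isogeny, so we may use the data of \S\ref{sec:data}. We now remove $\fs$ from $S$.

By Theorem \ref{thm:parity}, $w(E/F)=(-1)^r$. So $E^{m_0}$ has analytic rank $r$, and $E^D$ has analytic rank $1-r$. Theorems \ref{thm:GZ} and \ref{thm:Kol}, applied to $y_1'$, and Theorem \ref{thm:parity} show that $\Sel(F,E^D[2^\infty])$ has corank $1-r$. Hence $\Sel(K,E[2^\infty])$ has corank one.

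Suppose that $z(1)=0$. For any $n$, take $d_1,\dots,d_n$ as in Proposition \ref{prop:cube}, with $i$ large. Let $d$ be a non-empty subproduct. Then $y_d$ and $y_d'$ are non-zero, and
\[
\ind(y_d)\le\nu(d)+J,\qquad\ind(y'_d)\le\nu(d)+J',
\]
where $J'$ is the analogue of $J$ for $a'$. By Theorem \ref{thm:GZ} and \eqref{eq:three}, the point $z(d)$ is non-zero and
\[
\hat h(z(d))=C_3\,\hat h(y_d)\,\hat h(y'_d)
\]
with $C_3$ independent of $d$.

Up to bounded powers of $2$, the point $z(d)$ and one of $y_d,y_d'$ lie in the Mordell--Weil group of the same twist of rank one. This twist is $E^d$ if $r=1$, and $E^{Dd}$ if $r=0$. The other point lies in a fixed group of rank one. Hence
\[
\ind(z(d))=\ind(y_d)+\ind(y_d')+O(1)\le2\nu(d)+O(1).
\]
On the other hand, $E^d$ has Tamagawa number $4$ at each of the $2\nu(d)$ primes of $K$ above $d$. So $\delta(E^d/K)\ge4\nu(d)$. Therefore
\[
2\ind(z(d))-\delta(E^d/K)\le O(1),
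\]
uniformly in $n$ and $d$. For large $n$ this contradicts Theorem \ref{thm:transfer}.

Thus $z(1)\neq0$. By Theorem \ref{thm:GZ}, the product $L(E,s)L(E^D,s)$ has a simple zero at $s=1$. So $\ord_{s=1}L(E,s)=r$. By Theorem \ref{thm:Kol}, $\sha(E/K)$ is finite. Hence $\sha(E/F)$ is finite and $\rk_\Z E(F)=r$. \qed

\end{document}
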